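# Universality of optimal scaling for the Metropolis-Adjusted Langevin Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The step size of the Metropolis-Adjusted Langevin Algorithm (MALA) is usually chosen by tuning its acceptance rate. The theory behind this rule is a scaling limit for very regular product targets, which predicts a mixing time of order $d^{1/3}$. The worst case over smooth log-concave targets is $d^{1/2}$. We determine how MALA behaves on each individual smooth log-concave target with condition number at most $d^{1/20}$, assuming neither product structure nor higher derivatives. At every step size $h$, the acceptance rate is $2\Phi(-\sigma(h)/2)+O(d^{-c})$, where $\sigma^2$ is an explicit transform of the spectral measure of the score under the Langevin generator. We identify the best warm-start mixing time up to universal constants, and prove that tuning to any fixed acceptance rate attains it. The optimal acceptance rate always lies between $0.171$ and $0.575$, and equals the classical $0.574$ in the limit under an averaged smoothness condition. The proof rests on an exact Stein identity for the log-acceptance ratio, obtained by reversing time along the proposal.

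## 1 Introduction

Metropolis–Hastings algorithms are a standard way to sample from a density $\pi\propto e^{-V}$ on $\mathbb R^d$, and MALA is the simplest of them that uses gradients. Its only parameter is the step size $h$, and there are two theories of how to choose it.

The first is the optimal scaling theory of Roberts and Rosenthal (1998). For i.i.d. product targets with many derivatives, it shows that $h$ should be of order $d^{-1/3}$ and should be tuned to accept $57.4\%$ of the proposals. Practitioners apply this rule to targets of every kind.

The second is the minimax theory of Chewi, Lu, Ahn, Cheng, Le Gouic and Rigollet (2021). They pointed out that the scaling limit needs independence, needs higher derivatives, and is only asymptotic. They then proved that the worst-case warm-start mixing time over smooth and strongly convex potentials is $\widetilde\Theta(d^{1/2})$.

A user faces one particular target, which is usually neither a product nor a worst case. This leads to the question we study.

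> For a given smooth log-concave target, what is the best step size, how fast does MALA then mix, and does tuning the acceptance rate find it?

**Related work.** The scaling limit has been extended to certain changes of measure from product or Gaussian laws (Beskos, Roberts and Stuart, 2009; Pillai, Stuart and Thiéry, 2012). Vogrinc and Kendall (2021) constructed rough product targets with anomalous scalings and anomalous optimal acceptance rates. They also stressed that reversibility ties the mean of the log-acceptance ratio to its variance.

On the non-asymptotic side, Wu, Schmidler and Chen (2022) sharpened the minimax bound to $\widetilde\Theta(\kappa\sqrt d)$, where $\kappa$ is the condition number. Chen and Gatmiry (2023) replaced $d$ by a uniform bound on the trace of the Hessian. Chen, Gatmiry and Jiang (2023) went below $\sqrt d$ for Metropolized leapfrog methods when the Hessian is Lipschitz in Frobenius norm. Qin (2026) obtained a spectral gap by randomizing the step size. These are guarantees over classes of targets, at prescribed step sizes.

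Warm starts can be computed (Altschuler and Chewi, 2024). Much more elaborate samplers now have better worst-case dimension dependence than MALA (Chen, Chewi, Lu and Zhang, 2026; OpenAI, 2026).

**Our contributions.** Let $(P_t)$ be the Langevin semigroup and $C_{\mathsf P}$ the Poincaré constant of $\pi$. Define $h_\star$ by
$$h_\star\,\|\nabla V-P_{h_\star}\nabla V\|_{L^2(\pi)}^2=1 .$$
For every target satisfying the assumptions of Section 2.1, we prove the following.

1. The log-acceptance ratio obeys a central limit theorem with explicit variance. This determines the acceptance rate at every step size (Theorem 1) and yields tuning rules valid for the whole class (Corollary 2).
2. Any step size whose acceptance rate is bounded away from $0$ and $1$ mixes in $O(C_{\mathsf P}/h_\star)$ steps from a warm start (Theorem 5).
3. No step size does better by more than a constant factor (Theorem 7).

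The rates $d^{1/3}$ and $d^{1/2}$ are the two extremes of this one formula. In particular, we obtain the $d^{1/3}$ mixing time under higher-order smoothness that Chewi et al. left open.

**Notation.** We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean (Hilbert–Schmidt) norm and inner product of vectors, matrices and tensors, and $\|F\|_q=(\mathbb E|F|^q)^{1/q}$. Functions of $x$ are integrated against $\pi$. The standard normal density and distribution function are $\phi$ and $\Phi$. The constants $c,C$, and those hidden in $\lesssim$ and $\asymp$, are universal unless subscripted. In an $L^q$ estimate they may also depend on $q$.

## 2 Preliminaries

### 2.1 Assumptions

We assume that $V\in C^2$, that $e^{-V}$ is integrable, and that $0\preceq\nabla^2V\preceq\beta I$. The condition number is $\kappa:=\beta C_{\mathsf P}$. Strong convexity is not required; if $V$ is $\alpha$-strongly convex, then $\kappa\le\beta/\alpha$.

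We rescale space so that $\beta=1$. Then **$\kappa$ is the exact Poincaré constant of $\pi$**. Throughout, $d$ exceeds a universal constant and
$$\kappa\le d^{1/20}.$$
We write $G=\nabla V$ and $H=\nabla^2V$.

### 2.2 Metropolis-Adjusted Langevin Algorithm (MALA)

From $x$, MALA proposes $y\sim Q(x,\cdot)=\mathcal N(x-hG(x),2hI)$ and accepts with probability $1\wedge e^{-\Delta}$, where
$$\Delta=\log\frac{\pi(x)Q(x,y)}{\pi(y)Q(y,x)}=V(y)-V(x)-\tfrac12\langle y-x,G(x)+G(y)\rangle+\tfrac h4\big(|G(y)|^2-|G(x)|^2\big).\tag{1}$$
The *acceptance rate* is $\mathsf a(h)=\mathbb E[1\wedge e^{-\Delta}]$, with $x\sim\pi$.

A law $\mu_0$ is *$M_0$-warm* if $\mu_0\le M_0\pi$. We write $\tau_{\rm mix}(\varepsilon,\mu_0)$ for the number of steps that the $\frac12$-lazy chain started at $\mu_0$ needs to come within $\varepsilon$ of $\pi$ in total variation.

### 2.3 The spectral measure of the score

The generator $\mathcal Lf=\operatorname{tr}\nabla^2f-\langle G,\nabla f\rangle$ and the semigroup $P_t=e^{t\mathcal L}$ act on vector fields coordinatewise. Let $m$ be the spectral measure of $G$, so that
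$$\mathbb E\langle G,P_tG\rangle=\int e^{-t\lambda}\,m(d\lambda).$$
Since $\mathbb EG=0$, the measure $m$ is supported on $[1/\kappa,\infty)$. Integration by parts and the Cramér–Rao inequality give
$$d/\kappa\le\int dm=\mathbb E\operatorname{tr}H\le d,\qquad \int\lambda\,dm=\mathbb E|H|^2\le d .\tag{2}$$
In particular $\kappa\ge1$. Define
$$R(h)=h\,\|G-P_hG\|_2^2=h\int(1-e^{-h\lambda})^2\,dm ,$$
so that $R(h_\star)=1$. The ratio $R(h)/h$ increases with $h$. By (2), for $h\le\kappa$,
$$\frac{h^3d}{4\kappa^3}\le R(h)\le h^2d,\qquad\text{and hence}\qquad d^{-1/2}\le h_\star\le2\kappa d^{-1/3}.\tag{3}$$

## 3 The Gaussian case

For $V=|x|^2/2$, formula (1) reads $\Delta=\frac h4(|y|^2-|x|^2)$. This is a sum of $d$ independent terms. When $h\asymp d^{-1/3}$, it is close to $\mathcal N(\sigma^2/2,\sigma^2)$ with $\sigma^2=h^3d/2$, and so $\mathsf a(h)$ is close to $2\Phi(-\sigma/2)$.

For a general potential there are no independent terms and no Taylor expansion. Nor can one simply compare the proposal with the Langevin diffusion. As Chewi et al. observed, the two are far apart at $h\asymp d^{-1/3}$: for the Gaussian, their relative entropy has order $h^2d\to\infty$. We will use the fact that the large part of this discrepancy is symmetric under time reversal, so that it cancels in $\Delta$.

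## 4 Acceptance rate

Define
$$K(u)=2+u-(2+3u+2u^2)e^{-u}.$$
This function is positive for $u>0$, satisfies $|K(u)-\frac56u^3|\lesssim u^4$, and is comparable to $u(1-e^{-u})^2$.

**Theorem 1.** *There is a number $\vartheta\in[0,1]$, depending on $V$ but not on $h$, such that the function*
$$\sigma^2(h)=\int K(h\lambda)\Big(1-\tfrac25\vartheta\,e^{-2\lambda d^{-1/4}}\Big)\frac{m(d\lambda)}{\lambda}\tag{4}$$
*satisfies*
$$\sup_{h>0}\big|\mathsf a(h)-2\Phi(-\sigma(h)/2)\big|\le Cd^{-c}.$$
*If $d^{-c}\le\sigma^2(h)\le c\log d$, then the law of $\Delta$ is within $Cd^{-c}$ of $\mathcal N(\sigma^2/2,\sigma^2)$ in total variation.*

Note that $\sigma^2(h)\asymp R(h)$. The number $\vartheta$ is defined in (17). For the standard Gaussian, $\vartheta=1$ and $m$ is an atom of mass $d$ at $1$, which recovers Section 3.

Following Roberts and Rosenthal, we call $h\,\mathsf a(h)$ the *efficiency*. We maximize it over $0<h\le1$.

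**Corollary 2.**

*(a) Every maximizer of the efficiency has acceptance rate in $[0.171,\,0.575]$.*

*(b) Every step size with acceptance rate $1/3$ attains at least $81\%$ of the maximal efficiency.*

*(c) Along any sequence of targets with bounded $\kappa$ and $\mathbb E|\nabla^3V|^2+\mathbb E|\nabla^4V|^2=o(d^{4/3})$, the optimal acceptance rate tends to $0.574\ldots$*

The expectations in (c) are $O(d)$ for regular product targets, and for models with smooth bounded-degree interactions.

We now describe the proof of Theorem 1. Let $W$ be $\sqrt2$ times a standard Brownian motion, and interpolate the proposal by
$$X_t=x-tG(x)+W_t\quad(0\le t\le h),\qquad y=X_h,\qquad D_t=G(X_t)-G(x).$$
For a functional $F$ of the path, let $F^*$ be the same functional of the reversed path $(X_{h-t})_t$. Given its endpoints, $X$ is a Brownian bridge. Therefore
$$\Delta^*=-\Delta,\qquad \mathbb EF^*=\mathbb E[e^{-\Delta}F].\tag{5}$$
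Define
$$U=\int_0^h(D_h-D_t)\,dt,\qquad \Gamma=\tfrac12\langle U,\,D_h-H(x)W_h\rangle,\qquad r=\tfrac12\int_0^h\big\langle D_t-\tfrac thD_h,\,D_h\big\rangle\,dt .$$

**Lemma 3 (Stein identity).** *Let $\chi:\mathbb R^d\to\mathbb R$ and $\psi:\mathbb R\to\mathbb R$ be locally Lipschitz. Suppose that $\chi(x)\psi(\Delta)$ and its gradient in $(x,y)$ are square integrable. Then*
$$\mathbb E[\chi\,\psi(\Delta)\,\Delta]=\mathbb E\big[\chi\,\psi(\Delta)(r+\Gamma)+\chi\,\psi'(\Delta)(\Gamma+\Gamma^*)+\psi(\Delta)\langle\nabla\chi,U\rangle\big].$$

If $r=0$ and $\Gamma=\Gamma^*=\sigma^2/2$, the case $\chi=1$ is Stein's characterization of $\mathcal N(\sigma^2/2,\sigma^2)$. The main work is to show that these equalities nearly hold.

**Proposition 4.** *If $h\le d^{-4/15}$, then for every $q\ge2$,*
$$\|r\|_q+\|\Gamma-\sigma^2/2\|_q\le C_q\,d^{-1/60}(1+\sigma^2).$$

Lemma 3 combines the forward–backward martingale decomposition of Lyons and Zheng (1988) with the Gaussian integration by parts approach to Stein's method (Chatterjee, 2009; Nourdin and Peccati, 2009). The proofs are in Appendix A.

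## 5 Upper bound

A good average acceptance rate does not by itself imply fast mixing. A thin region where proposals are rejected could cut the space in two and still be invisible in the average. The next theorem shows that this does not happen.

**Theorem 5.** *Fix $a\in(0,1/2)$ and $k\ge1$, and let $d\ge d_0(a,k)$. Suppose that $a\le\mathsf a(h)\le1-a$. Then $h\asymp_ah_\star$. Moreover, for every $M_0$-warm $\mu_0$ and every $\varepsilon\in(0,1)$ with $M_0/\varepsilon\le d^k$,*
$$\tau_{\rm mix}(\varepsilon,\mu_0)\le C_a\,\frac{\kappa}{h_\star}\,\log\frac{2M_0}{\varepsilon}.$$

The proof, in Appendix B, applies Lemma 3 with a weight $\chi$ that lives near the boundary of an arbitrary set.

We have $R(h)\le h^2\int\lambda\,dm$ and $R(h)\le h^3\int\lambda^2dm$. Bochner's formula gives $\int\lambda^2dm=\mathbb E|\nabla^3V|^2+\mathbb E\operatorname{tr}H^3$. This proves the following.

**Corollary 6.** *In Theorem 5,*
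$$\frac1{h_\star}\le\min\Big\{\big(\mathbb E|\nabla^2V|^2\big)^{1/2},\ \big(\mathbb E|\nabla^3V|^2+\mathbb E\operatorname{tr}(\nabla^2V)^3\big)^{1/3}\Big\},$$
*where the second term is infinite if $V\notin C^3$. For fixed $M_0$ and $\varepsilon$, tuned MALA therefore mixes in $O(\kappa d^{1/2})$ steps, and in $O(\kappa d^{1/3})$ steps if $\mathbb E|\nabla^3V|^2=O(d)$.*

The last condition holds, for example, when the Hessian is $O(1)$-Lipschitz in Frobenius norm.

## 6 Lower bound

The matching lower bound holds for each target and each step size.

**Theorem 7.** *For every $h>0$ there is a $2$-warm law $\mu_0$ such that, for all $\varepsilon\in(0,c)$,*
$$\tau_{\rm mix}(\varepsilon,\mu_0)\ge c\,\frac{\kappa}{h_\star}\,\log\frac c\varepsilon .$$

Together, Theorems 5 and 7 show that tuning the acceptance rate is optimal up to a constant factor on every target. By (3), $\kappa/h_\star\ge d^{1/3}/2$. Thus no target in the class lets MALA beat the Gaussian rate. The proof is in Appendix C.

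## 7 Conclusion

The acceptance formula of optimal scaling theory holds without independence or higher derivatives. What varies from one target to another is the growth of $\sigma^2(h)$, and this growth determines the mixing time. Three questions remain.

**Conditioning and rates.** Some restriction on $\kappa$ is needed for Theorem 1, since a single stiff direction can dominate $\Delta$. We have not optimized the exponent $1/20$ or the rate $d^{-c}$.

**Cold starts.** Our results concern stationarity and polynomially warm starts. They do not describe the transient phase.

**Hamiltonian Monte Carlo.** An analogue of Lemma 3 for several leapfrog steps would be a natural route to justifying the tuning rules used for that algorithm.

## Appendix A. Proof of the acceptance formula

### A.1 High-level overview of the proof

We prove Lemma 3 in Section A.2. Section A.3 compares the proposal with the Langevin diffusion. We use that comparison to show that $r$ and $\Gamma$ concentrate (A.4) and to compute their means (A.5), which proves Proposition 4. Tail bounds and the normal approximation follow in A.6 and A.7, and Corollary 2 in A.8. Standard analytic tools are collected in A.9.

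We may assume that all derivatives of $V$ of order at least two exist and are bounded; no estimate will depend on these bounds. Indeed, replace $V$ by $V*\mathcal N(0,\tau I)$. This preserves the Hessian bounds, and the potential and its gradient converge uniformly as $\tau\to0$. Hence $\kappa$, the law of $\Delta$, and the stationary one-step law of the chain converge. By synchronous coupling, so does the Laplace transform of $m$. All conclusions pass to the limit along a subsequence on which $\vartheta$ converges.

Unless stated otherwise, $h\le d^{-4/15}$. Put
$$\delta=d^{-1/30},\qquad\rho=\|G-P_hG\|_2+h^{-1/2}.$$
We repeatedly use the bounds
$$1\le\sqrt h\rho\le h\rho^2\asymp1+\sigma^2,\qquad h^2\sqrt d\le\delta,\qquad\sqrt{h\kappa}\le\delta.\tag{6}$$
They imply $h^{3/2}\sqrt d\le\delta\rho$ and $\sqrt\kappa\le\delta\rho$. We write
$$F\approx F'\quad\text{if}\quad\|F-F'\|_q\le C_q\sqrt\delta\,h\rho^2\ \text{ for every }q.$$
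Proposition 4 says that $r\approx0$ and $\Gamma\approx\sigma^2/2$.

We write $\mathbb E_x$ for expectation given $x$. For a matrix field $N$, set
$$(\operatorname{div}_\pi N)_i=\sum_j(\partial_jN_{ij}-N_{ij}G_j).$$
A vector field is treated as a single row. Then $\mathbb E\langle N,\nabla F\rangle=-\mathbb E\langle\operatorname{div}_\pi N,F\rangle$.

### A.2 Proof of the Stein identity

Let $\mathcal I=\frac12\int_0^h\langle D_t,dW_t\rangle$ and $\bar G=h^{-1}\int_0^hG(X_t)\,dt$. By Itô's formula,
$$2\mathcal I=V(y)-V(x)-\langle G(x),y-x\rangle-\int_0^h\operatorname{tr}H(X_t)\,dt+h\langle\bar G-G(x),G(x)\rangle .$$
Subtract the same expression for the reversed path. The trace terms cancel. Comparing with (1), we get
$$\Delta-(\mathcal I-\mathcal I^*)=\frac h2\Big\langle\bar G-\frac{G(x)+G(y)}2,\;G(y)-G(x)\Big\rangle=r.\tag{7}$$

Differentiating (1) gives $\nabla_x\Delta=\frac12(D_h-H(x)W_h)$. Hence
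$$\Gamma=\langle U,\nabla_x\Delta\rangle,\qquad\Gamma^*=-\langle U^*,\nabla_y\Delta\rangle,\qquad\text{where}\quad U^*=-\int_0^hD_t\,dt.$$

Let $F(x,y)$ be Lipschitz with compact support. Gaussian integration by parts, conditionally on $x$, gives
$$\mathbb E[F\mathcal I]=-\mathbb E\langle\nabla_yF,U^*\rangle .$$
Apply this to $e^{-\Delta}F^*$ and use (5) twice:
$$\mathbb E[F\mathcal I^*]=\mathbb E[e^{-\Delta}F^*\mathcal I]=-\mathbb E\langle\nabla_xF+F\nabla_x\Delta,\,U\rangle .$$
Together with (7), this yields
$$\mathbb E[F\Delta]=\mathbb E\big[F(r+\Gamma)+\langle\nabla_xF,U\rangle-\langle\nabla_yF,U^*\rangle\big].$$
The variables $\Delta,r,\Gamma,U,U^*$ have finite moments of all orders. A cutoff therefore extends the identity to every locally Lipschitz $F$ with $F,\nabla F\in L^2$. Take $F=\chi(x)\psi(\Delta)$. ∎

### A.3 Comparison with the Langevin diffusion

For $0<t\le h$, define
$$g_t(x)=\mathbb E_xD_t,\qquad H_t(x)=\mathbb E_xH(X_t),\qquad\mathcal T_t(x)=\mathbb E_x\nabla^3V(X_t),\qquad Z_t=D_t-H_tW_t .$$
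Given $x$, the first and second Wiener chaos components of $D_t$ are $H_tW_t$ and $\frac12\mathcal T_t[W_t^{\otimes2}-2tI]$.

The map $x\mapsto x-tG(x)$ is $1$-Lipschitz, so $x\mapsto D_t$ is $2$-Lipschitz with values in $L^2(W)$. Its orthogonal projections $g_t$ and $Z_t$ are then $2$-Lipschitz as well.

For a fixed vector $v$, the first chaos component of $H(X_t)v$ is $\mathcal T_t[v]W_t$. Bessel's inequality and duality give, for vectors $v$ and matrices $N$,
$$|\mathcal T_t[v]|\le|v|/\sqrt{2t},\qquad|\mathcal T_t[N]|\le|N|/\sqrt{2t}.\tag{8}$$
Direct differentiation gives
$$\nabla g_t=H_t-(I+tH_t)H,\qquad\partial_vH_t=\mathcal T_t[(I-tH)v],\qquad\operatorname{div}_\pi H_t=\partial_tg_t-t\,\mathcal T_t[H].\tag{9}$$
By (8) and (6), we have the pointwise bound
$$h\,|\operatorname{div}_\pi H_t-\partial_tg_t|\le\delta\rho.\tag{10}$$

Let $\bar X$ solve $d\bar X_t=-G(\bar X_t)\,dt+dW_t$ with $\bar X_0=x$. This process is stationary and reversible. Put
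$$\bar D_t=G(\bar X_t)-G(x),\qquad M=\nabla P_hG .$$
Convexity gives $\|\nabla P_tG\|_{\rm op}\le1$ for all $t$. We write $M$ for $M(x)$ when no argument is shown.

**Lemma 8.** *For $0\le s\le t\le h$:*

*(a) $\|D_t-\bar D_t\|_2\le\delta\rho$, and hence $\|g_t-(P_tG-G)\|_2\le\delta\rho$.*

*(b) $\|\mathcal LP_hG\|_2\le\rho/h$ and $\|M(\bar X_t)-M(\bar X_s)\|_2\lesssim\rho/\sqrt h$.*

*(c) Each of $\|\bar D_t-MW_t\|_2$, $\|D_t-MW_t\|_2$ and $\sqrt t\,\|H_t-M\|_2$ is $O(\rho)$.*

*(d) $\|g_t\|_q\le\|(\mathbb E_x|Z_t|^2)^{1/2}\|_q\lesssim\rho$.*

*Proof.* (a) We have $X_t-\bar X_t=\int_0^t\bar D_s\,ds$ and $\|\bar D_s\|_2^2=2\int(1-e^{-s\lambda})\,dm\le2sd$. Thus $\|X_t-\bar X_t\|_2\le h^{3/2}\sqrt d\le\delta\rho$.

(b) The first bound follows from $ue^{-u}\le1-e^{-u}$. Bochner's formula then gives $\|\nabla M\|_2\le\rho/h$. Now use the spectral estimate $\|F(\bar X_t)-F(\bar X_s)\|_2^2\le2(t-s)\|\nabla F\|_2^2$.

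(c) Replacing $G$ by $P_hG$ changes $\bar D_t$ by at most $2\rho$ in $L^2$. By Itô's formula,
$$P_hG(\bar X_t)-P_hG(x)-MW_t=\int_0^t\mathcal LP_hG(\bar X_s)\,ds+\int_0^t\big(M(\bar X_s)-M\big)\,dW_s ,$$
which is $O(\rho)$ by (b). This proves the first bound. The second follows from (a), and the third by projecting onto the first chaos.

(d) Projecting the second bound in (c) away from the first chaos gives $\|Z_t\|_2\lesssim\rho$. The conditional norm of $Z_t$ is $2$-Lipschitz in $x$, and $\sqrt\kappa\le\rho$. Apply Lemma 12. ∎

Let $\omega$ denote either the point mass at $h$ or the probability measure $2t\,dt/h^2$ on $[0,h]$. Set
$$H_\omega=\int H_t\,\omega(dt),\qquad G_\omega=\int P_tG\,\omega(dt).$$
For the second choice of $\omega$ we also write $\widehat H=H_\omega$.

**Lemma 9.** *There is a $C\delta^{-1/2}$-Lipschitz vector field $b_\omega$ such that*
$$\|h\operatorname{div}_\pi H_\omega-b_\omega\|_q+\|b_\omega-h\mathcal LG_\omega\|_2\lesssim\sqrt\delta\,\rho,\qquad\|b_\omega\|_q\lesssim\rho .$$

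*Proof.* For the second measure, take
$$b_\omega=\frac2h\int_0^ht\,\partial_tg_t\,dt=\frac2h\int_0^h(g_h-g_t)\,dt .$$
In the same way, $h\mathcal LG_\omega=\frac2h\int_0^h(P_h-P_t)G\,dt$. The first claim follows from (10) and Lemma 8(a).

For the point mass, let $h'=(1-\sqrt\delta)h$ and $b_\omega=\delta^{-1/2}(g_h-g_{h'})$. Lemma 8(a) and the spectral theorem give $\|b_\omega-h\mathcal LP_hG\|_2\lesssim\sqrt\delta\rho$.

For $t\in[h',h]$, let $\Xi_t$ be the expectation of $G(X_t)$ given $x$ and $(W_s)_{s\le h/2}$. By Lemma 8(a), $\Xi_t$ is within $\delta\rho$ of $P_{t-h/2}G(\bar X_{h/2})$ in $L^2$. Stationarity and the spectral theorem then give
$$\|\Xi_h-\Xi_t\|_2\lesssim\sqrt\delta\rho .$$
The conditional $L^2$ norm of $\Xi_h-\Xi_t$ is $2$-Lipschitz in $x$. By Lemma 12 and $\sqrt\kappa\le\delta\rho$, it obeys the same bound in $L^q(\pi)$.

The first two chaos components of $\Xi_t$ are $H_tW_{h/2}$ and $\frac12\mathcal T_t[W_{h/2}^{\otimes2}-hI]$. Hence
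$$\sqrt h\,\|H_h-H_t\|_q+h\,\|\mathcal T_h-\mathcal T_t\|_q\lesssim\sqrt\delta\rho .$$
By (8) and (9), $|\nabla(H_h-H_t)|\le|\mathcal T_h-\mathcal T_t|+\sqrt{hd}$. The divergence inequality (Lemma 13) now gives
$$h\,\|\operatorname{div}_\pi(H_h-H_t)\|_q\lesssim\sqrt\delta\rho.$$
Averaging over $t\in[h',h]$ and using (10) proves the first claim.

In both cases $\|h\mathcal LG_\omega\|_2\lesssim\rho$. The bound on $\|b_\omega\|_q$ follows from Lemma 12. ∎

### A.4 Concentration

We show that $r\approx\mathbb Er$ and $\Gamma\approx\mathbb E\Gamma$.

**Step 1: conditioning on $x$.** Each of $r$ and $\Gamma$ is an integral over $[0,h]$ of an inner product of two vectors. Given $x$, these vectors are $C\sqrt h$-Lipschitz functions of a standard Gaussian vector. Their $L^q$ norms are $O(\sqrt{hd})$, because $\|G\|_q\lesssim\sqrt d$. The Gaussian case of Lemma 12 gives
$$\|r-\mathbb E_xr\|_q+\|\Gamma-\mathbb E_x\Gamma\|_q\lesssim h^2\sqrt d\le\delta .$$

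**Step 2: the conditional means.** Since $Z_t$ is orthogonal to the first chaos,
$$\mathbb E_xr=\frac12\int_0^h\mathbb E_x\big\langle Z_t-\tfrac thZ_h,Z_h\big\rangle\,dt+\frac{h^2}2\langle H_h,\widehat H-H_h\rangle,$$
$$\mathbb E_x\Gamma=\frac12\int_0^h\mathbb E_x\langle Z_h-Z_t,Z_h\rangle\,dt+\frac{h^2}2\langle2H_h-\widehat H,H_h-H\rangle .$$
By Lemma 8(d), the gradients of the two integrals are $O(h\rho)$ in $L^q$. By Lemma 12, the integrals fluctuate by $O(h\rho\sqrt\kappa)=O(\delta h\rho^2)$.

The remaining terms are combinations, with bounded total weight, of the functions $h^2\langle H_\omega,H_t-H\rangle$ for $0<t\le h$. It suffices to show that these concentrate, uniformly in $t$.

**Step 3: the unsmoothed Hessian.** We have no bound on the derivatives of $H$, so we absorb $H$ into a divergence. Let $\tilde g=(I-tH_t)g_t$. By (9),
$$\nabla\tilde g=H_t-H-tH_t^2+E,\qquad E=t^2H_t^2H-t\,\mathcal T_t[g_t](I-tH).$$
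By (8), $\|E\|_q\lesssim\sqrt h\rho$. Since $|H_\omega|\le\sqrt d$, we get $h^2\langle H_\omega,E\rangle\approx0$.

The vector field $Y=H_\omega\tilde g$ satisfies $\|Y\|_q\lesssim\rho$. By (8) and (9), it also satisfies $\|\nabla Y\|_q\lesssim\sqrt d+\rho/\sqrt h$. Lemma 13 and (6) give $h^2\operatorname{div}_\pi Y\approx0$. On the other hand,
$$\operatorname{div}_\pi Y=\langle H_\omega,\nabla\tilde g\rangle+\langle\operatorname{div}_\pi H_\omega,\tilde g\rangle .$$
Using Lemma 9 and $|\tilde g-g_t|\le h|g_t|$, we conclude that
$$h^2\langle H_\omega,H_t-H\rangle\approx-h\langle b_\omega,g_t\rangle+h^2t\,\langle H_\omega,H_t^2\rangle .$$

The first term on the right has gradient $O(h\rho/\sqrt\delta)$ in $L^q$, so it fluctuates by $O(h\rho\sqrt{\kappa/\delta})=O(\sqrt\delta h\rho^2)$. The second is $Ch^{5/2}\sqrt d$-Lipschitz by (8) and (9), so it fluctuates by $O(\delta^2)$. This proves the concentration.

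### A.5 The means

Define
$$\Theta_t=\mathbb E\operatorname{tr}\big(\nabla P_tG\;H\;(\nabla P_tG)^{\mathsf T}\big),\qquad e_t=\mathbb E\langle\nabla P_tG,M\rangle=\int\lambda e^{-(t+h)\lambda}\,dm .$$

**Step 1: the proposal.** By (9) and integration by parts,
$$\mathbb E\langle H_t,M\rangle=-\mathbb E\langle g_t+G,\mathcal LP_hG\rangle+t\,\mathbb E\operatorname{tr}(H_tHM^{\mathsf T}).$$
By Lemma 8, the first term is $e_t+O(\delta\rho^2/h)$ and the second is $t\Theta_h+O(\sqrt{td}\,\rho)$. Hence
$$h^2\,\mathbb E\langle H_t,M\rangle\approx h^2(e_t+t\Theta_h).\tag{11}$$
Next, $\mathbb E\langle H_\omega,H-M\rangle=-\mathbb E\langle\operatorname{div}_\pi H_\omega,G-P_hG\rangle$. Lemma 9 lets us replace $\operatorname{div}_\pi H_\omega$ by $\mathcal LG_\omega$. Adding the $\omega$-average of (11), we obtain
$$h^2\,\mathbb E\langle H_\omega,H\rangle\approx h^2\int\Big(\int\lambda e^{-t\lambda}\,dm+t\Theta_h\Big)\,\omega(dt).\tag{12}$$

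**Step 2: the diffusion.** Fix $t'\le t\le h$. Let $N_s=\nabla P_{t-s}G(\bar X_s)$ and $J_s=\nabla_x\bar X_s$. Then
$$G(\bar X_t)=P_tG(x)+\int_0^tN_s\,dW_s,\qquad\nabla P_tG=\mathbb E_x[N_sJ_s].$$
Moreover, $I-J_s=\int_0^sH(\bar X_u)\,du$ up to an error of operator norm at most $s^2$. Therefore
$$\mathbb E\langle N_s,M\rangle=e_t+\int_0^s\mathbb E\operatorname{tr}\big(N_sH(\bar X_u)M^{\mathsf T}\big)\,du+O(h^2d).$$

The spectral theorem gives $\|\nabla P_{t-s}G-M\|_2\le\rho/\sqrt{t-s}$. Together with Lemma 8(b), this lets us replace both $N_s$ and $M$ in the trace by $M(\bar X_u)$, at a cost of $O(\sqrt d\,\rho/\sqrt{t-s})$. By stationarity, the resulting expectation is $\Theta_h$. Integrating over $s\le t'$ gives
$$h\,\mathbb E\langle\bar D_t,MW_{t'}\rangle=2h\int_0^{t'}\mathbb E\langle N_s,M\rangle\,ds\approx h\,(2t'e_t+t'^2\Theta_h).$$
Since $\mathbb E\langle D_t,MW_{t'}\rangle=2t'\,\mathbb E\langle H_t,M\rangle$, comparison with (11) yields
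$$h\,\mathbb E\langle D_t-\bar D_t,MW_{t'}\rangle\approx h\,(2tt'-t'^2)\,\Theta_h.\tag{13}$$

**Step 3: the mean of $r$.** Write
$$\langle D_t,D_h\rangle-\langle\bar D_t,\bar D_h\rangle=\langle D_t-\bar D_t,D_h\rangle+\langle\bar D_t,D_h-\bar D_h\rangle .$$
By Lemma 8(a,c), we may replace the factor $D_h$ in the first term by $MW_h$, and the factor $\bar D_t$ in the second by $MW_t$. The cost is $O(\delta\rho^2)$ in expectation. By adaptedness, $W_h$ may then be replaced by $W_t$. Now (13) gives
$$h\,\mathbb E\langle D_t,D_h\rangle\approx h\,\mathbb E\langle\bar D_t,\bar D_h\rangle+2h^2t\,\Theta_h.\tag{14}$$

Insert (14) into the definition of $r$. The terms involving $\Theta_h$ cancel. What remains is the mean of the functional $r$ along $\bar X$. By (7), this functional changes sign under time reversal, so its mean along $\bar X$ vanishes. Thus $\mathbb Er\approx0$.

**Step 4: the mean of $\Gamma$.** Lemma 3 with $\chi=\psi=1$ gives $\mathbb E\Gamma=\mathbb E\Delta-\mathbb Er$, so it suffices to compute $\mathbb E\Delta$. Rewrite (1) as
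$$\Delta=V(y)-V(x)-\tfrac12\langle W_h,G(x)+G(y)\rangle+h\langle G(x),G(y)\rangle+\tfrac h4|D_h|^2 .$$
Integration by parts in $x$ gives $\mathbb E\langle G(x),G(X_t)\rangle=\mathbb E\operatorname{tr}H_t-t\,\mathbb E\langle H_t,H\rangle$. With Itô's formula for $V(X_t)$, this yields the exact identity
$$\mathbb E\Delta=\frac{h^2}2\,\mathbb E\langle\widehat H,H\rangle-h^2\,\mathbb E\langle H_h,H\rangle+\frac h4\,\mathbb E|D_h|^2 .\tag{15}$$

Substitute (12) and (14), and put $u=h\lambda$. The integrand against $m(d\lambda)/\lambda$ is
$$1-(1+u)e^{-u}-u^2e^{-u}+\tfrac u2(1-e^{-u})=\tfrac12K(u).$$
The coefficient of $h^3\Theta_h$ is $\frac13-1+\frac12=-\frac16$. Therefore
$$2\,\mathbb E\Delta\approx\int K(h\lambda)\,\frac{m(d\lambda)}\lambda-\frac13h^3\Theta_h.\tag{16}$$

It remains to remove the dependence of $\Theta_h$ on $h$. Let $t_0=d^{-1/4}$, so that $h/t_0\le\sqrt\delta$. The spectral theorem gives
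$$\|\nabla P_{t_0}G-M\|_2^2\le t_0\|\mathcal LP_hG\|_2^2\le t_0\rho^2/h^2.$$
Hence $h^3|\Theta_{t_0}-\Theta_h|\le2h^2\sqrt{t_0d}\,\rho\le2d^{-1/40}h\rho^2$, which is negligible. Define
$$\vartheta=\Theta_{t_0}\big/\|\mathcal LP_{t_0}G\|_2^2 .\tag{17}$$
Bochner's formula shows that $\vartheta\in[0,1]$. By definition,
$$\frac13h^3\Theta_{t_0}=\frac25\vartheta\int\frac56u^3e^{-2t_0\lambda}\,\frac{m(d\lambda)}\lambda .$$
Since $u^4e^{-2t_0\lambda}\lesssim\sqrt\delta\,K(u)$, we may replace $\frac56u^3$ by $K(u)$. Then (16) becomes $2\,\mathbb E\Delta\approx\sigma^2(h)$. This proves Proposition 4. ∎

### A.6 Tail bounds

**Lemma 10.** *Let $h\le d^{-4/15}$, $\widetilde\Delta=\Delta\wedge\log d$ and $L=C(1+\sigma^2)$. For every $\ell\ge0$,*
$$\mathbb Ee^{\ell\widetilde\Delta}\le C_\ell\,e^{L(\ell+\ell^2)} .$$
*If $z:\mathbb R^d\to\mathbb R$ is $h^{-1/2}$-Lipschitz, then for every $k$,*
$$\mathbb Ee^{\widetilde\Delta-4z(x)^2}\le e^{3L+16L^2}\big(\mathbb Ee^{-3z(x)^2}+C_kd^{-k}\big).$$

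*Proof.* Given $x$, the variable $\langle\nabla z,U\rangle$ fluctuates by $O(h)$ in $L^q$. Its conditional mean is bounded in absolute value by $h^{-1/2}\int_0^h|g_h-g_t|\,dt$. This is a $4\sqrt h$-Lipschitz function of $x$ with mean $O(\sqrt h\rho)$.

Combine these facts with Proposition 4 and Markov's inequality for a large moment. Since $L\lesssim d$, the excess
$$\xi=\big(|r|+|\Gamma|+|\langle\nabla z,U\rangle|-L\big)_+$$
satisfies $\mathbb E\xi\le C_kd^{-k}$ for every $k$. By (5), we also have $\mathbb E[\mathbf 1_{\Delta\le\log d}\,\xi^*]\le d\,\mathbb E\xi$.

Apply Lemma 3 to $F=e^{-\theta z^2}e^{\ell\widetilde\Delta}$, where $0\le\theta\le4$. Since $\widetilde\Delta\le\Delta$ and $(1+\theta|z|)F\lesssim d^\ell$, we obtain
$$\mathbb E[F\widetilde\Delta]\le L\,\mathbb E\big[F\,(1+2\ell+2\theta|z|)\big]+C_{k,\ell}\,d^{-k}.$$
For $\theta=0$, the left side is $\partial_\ell\mathbb EF$, and Grönwall's inequality gives the first claim.

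For the second claim, take $\theta=3+\ell$ with $\ell\in[0,1]$. Using $8L|z|-z^2\le16L^2$,
$$\frac{d}{d\ell}\mathbb EF=\mathbb E[F(\widetilde\Delta-z^2)]\le(3L+16L^2)\,\mathbb EF+C_kd^{-k}.$$
Integrate from $\ell=0$ to $\ell=1$. ∎

**Lemma 11.** *For every $k$, we have $\mathsf a(h)\le2e^{-\sigma^2/64}+C_kd^{-k}$ if $h\le d^{-4/15}$, and $\mathsf a(h)\le C_kd^{-k}$ if $h>d^{-4/15}$.*

*Proof.* In the first case we may assume $\sigma\ge1$. By Proposition 4, every moment of
$$\xi=\big(|r|+|\Gamma-\sigma^2/2|-\sigma^2/20\big)_+$$
is smaller than any power of $1/d$. Let $\Psi(\theta)=\mathbb Ee^{-\theta\Delta}$ for $\theta\in[\frac18,\frac14]$; note that $\Psi\le1$. By Lemma 3,
$$-\Psi'(\theta)=\mathbb E\big[e^{-\theta\Delta}\big(r+(1-\theta)\Gamma-\theta\Gamma^*\big)\big]\ge\frac{\sigma^2}8\Psi(\theta)-\mathbb E[e^{-\theta\Delta}(\xi+\xi^*)].$$
By (5) and Hölder's inequality, the last expectation is at most $2\|\xi\|_8$. Therefore $\mathsf a(h)\le\Psi(1/4)\le e^{-\sigma^2/64}+C_kd^{-k}$.

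In the second case, translate so that $\mathbb Ex=0$, and let
$$F=|y|^2-|x|^2=2\langle W_h,x-hG(x)\rangle+|W_h|^2-2h\langle x,G(x)\rangle+h^2|G(x)|^2 .$$
Since $\mathbb E\langle x,G\rangle=d$, we have $\mathbb EF=h^2\,\mathbb E|G|^2\ge h^2d/\kappa$. Lemma 12 gives $\|x\|_q\lesssim\sqrt{\kappa d}$, and then
$$\|F-\mathbb EF\|_q\lesssim\sqrt{\kappa d}\,(\sqrt h+h^2)+h\kappa\sqrt d\lesssim d^{-1/40}\,\mathbb EF .$$
Since $F^*=-F$, identity (5) gives $\mathsf a(h)\le2\,\mathbb P(F\le0)\le C_kd^{-k}$. ∎

### A.7 Proof of Theorem 1

If $h>d^{-4/15}$, then $\sigma^2\gtrsim d^{1/20}$ by (3). Lemma 11 therefore covers this case, and more generally every case with $\sigma^2\ge c\log d$.

If $\sigma^2\le d^{-1/120}$, note that $1-\mathsf a(h)$ is the total variation distance between the laws of $(x,y)$ and $(y,x)$. By Pinsker's inequality it is at most $\sqrt{\mathbb E\Delta/2}\le Cd^{-c}$.

In the remaining range, let $N\sim\mathcal N(\sigma^2/2,\sigma^2)$ have density $p$, and put $B=\frac1{480}\log d$. Let $f$ be continuous with $|f|\le2$, with $\mathbb Ef(N)=0$, and with $f=0$ on $[B,\infty)$. The function
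$$\psi(t)=\frac1{\sigma^2p(t)}\int_t^\infty fp$$
solves $(t-\sigma^2/2)\psi-\sigma^2\psi'=f$ and vanishes on $[B,\infty)$. The usual Mills ratio bounds give $|\psi|\lesssim\sigma^{-1}$ and $|\psi'|\lesssim\sigma^{-2}$.

By (5), $\mathbb E[\mathbf 1_{\Delta\le B}|\Gamma^*-\sigma^2/2|]\le e^B\,\mathbb E|\Gamma-\sigma^2/2|$. Lemma 3 and Proposition 4 therefore give
$$|\mathbb Ef(\Delta)|\lesssim(\sigma^{-1}+\sigma^{-2})\,e^B\,d^{-1/60}(1+\sigma^2)\lesssim d^{-c}.\tag{18}$$

Let $\zeta:\mathbb R\to[0,1]$ be continuous, equal to $1$ below $B-1$ and to $0$ above $B$. If the constant in $\sigma^2\le c\log d$ is small enough, then $N$ and $\Delta$ each exceed $B-1$ with probability $O(d^{-c})$. For $\Delta$ this follows from Lemma 10 with $\ell=1$.

Given a continuous $f_0$ with $|f_0|\le1$, apply (18) to
$$f=\zeta\cdot\Big(f_0-\frac{\mathbb E[\zeta f_0](N)}{\mathbb E\zeta(N)}\Big).$$
This yields $|\mathbb Ef_0(\Delta)-\mathbb Ef_0(N)|\lesssim d^{-c}$, which is the total variation bound. Finally, $\mathbb E[1\wedge e^{-N}]=2\Phi(-\sigma/2)$. ∎

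### A.8 Proof of Corollary 2

We first show that
$$\tfrac45\le uK'(u)/K(u)\le3 .\tag{19}$$
The upper bound is equivalent to $(6+2u)e^u\ge6+8u+5u^2+2u^3$, which follows from the exponential series.

The lower bound is equivalent to $(8-u)e^u\le8+7u+3u^2+10u^3$. This is trivial for $u\ge8$. For $u\le8$ it follows from the expansion $(8-u)e^u=\sum_j(8-j)u^j/j!$ and the bound $\sum_{j=3}^7(8-j)8^{j-3}/j!<10$.

For $h\ge h_\star$ we have $\sigma^2(h)\gtrsim h/h_\star$. Hence Theorem 1 and Lemma 11 give
$$\sup_{h\le1}\big|h\,\mathsf a(h)-2h\,\Phi(-\sigma(h)/2)\big|=o(h_\star),$$
uniformly over the class. It therefore suffices to study $2h\,\Phi(-z)$ as a function of $z=\sigma(h)/2$. Its maximum has order $h_\star$.

By (4) and (19), $d\log h/d\log z\in[\frac23,\frac52]$. The function $z\phi(z)/\Phi(-z)$ is increasing. It equals $\frac23$ at $z_-=0.561\ldots$ and $\frac52$ at $z_+=1.368\ldots$ Thus $h\,\Phi(-z)$ increases for $z<z_-$ and decreases for $z>z_+$, at rates bounded uniformly over targets. Since $2\Phi(-z_-)=0.574\ldots$ and $2\Phi(-z_+)=0.171\ldots$, part (a) follows.

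For (b), let $\Phi(-z_0)=1/6$. The bounds on $d\log h/d\log z$ give
$$h(z)/h(z_0)\le\max\{(z/z_0)^{2/3},(z/z_0)^{5/2}\}.$$
Up to $o(1)$, the relative efficiency at $z_0$ is therefore at least
$$\min\Big\{\frac{z_0^{2/3}\Phi(-z_0)}{z_-^{2/3}\Phi(-z_-)},\ \frac{z_0^{5/2}\Phi(-z_0)}{z_+^{5/2}\Phi(-z_+)}\Big\}=0.818\ldots$$

For (c), we have $\nabla\mathcal LG=\mathcal LH-H^2$. Bochner's formula gives
$$\int\lambda^3dm\le2\big(\mathbb E|\nabla^4V|^2+\mathbb E|\nabla^3V|^2+d\big)=o(d^{4/3}).$$
Since $|K(u)-\frac56u^3|\lesssim u^4$, it follows that $\sigma^2(h)=Jh^3+o(1)$ for $h=O(h_\star)$, where $J$ does not depend on $h$. On compact ranges of $z>0$, the efficiency is then asymptotically proportional to $z^{2/3}\Phi(-z)$. The unique maximizer of this function is $z_-$. ∎

### A.9 Auxiliary lemmas

We use Bochner's formula in the integrated form
$$\|\mathcal LF\|_2^2=\|\nabla^2F\|_2^2+\mathbb E\operatorname{tr}(\nabla F\,H\,\nabla F^{\mathsf T}).$$
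The next lemma is a standard consequence of the Poincaré inequality; see, for example, Milman (2009).

**Lemma 12.** *For $q\ge2$ and scalar $f$, we have $\|f-\mathbb Ef\|_q\le C_q\sqrt\kappa\,\|\nabla f\|_q$ under $\pi$. The same holds under a standard Gaussian law, with $\kappa$ replaced by $1$. In particular, a Lipschitz map $F$ into a Hilbert space satisfies $\|F\|_q\le\|F\|_2+C_q\sqrt\kappa\operatorname{Lip}(F)$.*

**Lemma 13 (divergence inequality).** *For $q\ge2$ and every smooth matrix field $N$,*
$$\|\operatorname{div}_\pi N\|_q\le C_q(\|N\|_q+\|\nabla N\|_q).$$

*Proof.* Let $\Lambda=(1-\mathcal L)^{1/2}$. We use two classical estimates, valid for $1<p<\infty$ with constants depending only on $p$:

- the Riesz transform bound $\|\nabla\Lambda^{-1}f\|_p\le C_p\|f\|_p$ for convex $V$ (Bakry, 1987; Carbonaro and Dragičević, 2013);
- the analyticity bound $\|\Lambda P_sf\|_p\le C_p(1+s^{-1/2})\|f\|_p$ for symmetric Markov semigroups (Stein, 1970).

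Both extend to vector-valued $f$: apply them to $\langle\xi,f\rangle$ and average over a standard Gaussian vector $\xi$.

The identity
$$\mathbb E\langle\Lambda N,f\rangle=\mathbb E\langle N,\Lambda^{-1}f\rangle+\mathbb E\langle\nabla N,\nabla\Lambda^{-1}f\rangle$$
and duality give $\|\Lambda N\|_q\lesssim\|N\|_q+\|\nabla N\|_q$.

Now let $p$ be the exponent conjugate to $q$. For each coordinate of a test function $f$,
$$P_t\nabla f-\nabla P_tf=\int_0^tP_{t-s}(H\nabla P_sf)\,ds .$$
The $L^p$ norm of this commutator is $O((t+\sqrt t)\|f\|_p)$. Since $\Lambda^{-1}$ is a constant multiple of $\int_0^\infty t^{-1/2}e^{-t}P_t\,dt$, we obtain
$$\|\Lambda^{-1}\nabla f\|_p\lesssim\|\nabla\Lambda^{-1}f\|_p+\|f\|_p\lesssim\|f\|_p .$$
The lemma follows from $\mathbb E\langle\operatorname{div}_\pi N,f\rangle=-\mathbb E\langle\Lambda N,\Lambda^{-1}\nabla f\rangle$. ∎

## Appendix B. Proof of the upper bound

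By Theorem 1, $\sigma(h)\asymp_a1$. Hence $h\asymp_ah_\star$, and $h\le d^{-4/15}$ by (3). Lemma 10 gives, for every $j$,
$$\mathbb P\big(\Delta>\tfrac1{10}\log d\big)\le C_{a,j}\,d^{-j}.\tag{20}$$

Fix a set $S$ with $d^{-k}/2\le\pi(S)\le1/2$. Let $\mathcal C$ be the event that exactly one of $x,y$ lies in $S$, and put
$$\mathcal F=\mathbb E[(1\wedge e^{-\Delta})\mathbf 1_{\mathcal C}].$$
This is twice the stationary flow out of $S$. We will show that
$$\mathcal F\ge c_a\sqrt{h/\kappa}\;\pi(S).\tag{21}$$

Let $z(x)=\Phi^{-1}(Q(x,S))$. By the Neyman–Pearson lemma for Gaussian shifts, $z$ is $(2h)^{-1/2}$-Lipschitz. Whichever side $x$ lies on,
$$\mathbb P(\mathcal C\mid x)\ge\Phi(-|z(x)|)\ge c\,e^{-z(x)^2}.\tag{22}$$

**Case 1: one of $\{z\ge0\}$ and $\{z\le0\}$ has mass below $\pi(S)/2$.** Then there is a set of mass at least $\pi(S)/2$ from which the proposal crosses with probability at least $1/2$. Thus $\mathbb P(\mathcal C)\ge\pi(S)/4$. By (20), $\mathcal F\ge d^{-1/10}\pi(S)/8$. This implies (21), because $\sqrt h\le d^{-2/15}$.

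**Case 2: both sets have mass at least $\pi(S)/2$.** We claim that
$$I:=\mathbb Ee^{-3z^2}\gtrsim\pi(|z|\le1)\gtrsim\sqrt{h/\kappa}\;\pi(S).$$
This is clear if $\pi(|z|\le1)\ge\pi(S)/4$. Otherwise, $\{z>1\}$ and $\{z<-1\}$ both have mass at least $\pi(S)/4$. Log-concave measures satisfy the Buser–Ledoux inequality
$$\mathbb E|f-\operatorname{med}f|\lesssim\sqrt\kappa\;\mathbb E|\nabla f|$$
(Ledoux, 2004). Applying it to $z$ clipped to $[-1,1]$ proves the claim.

In particular $I\ge c_ad^{-k-1}$, so additive errors of order $d^{-k-2}$ are negligible. By Cauchy–Schwarz,
$$\big(\mathbb E[\mathbf 1_{\mathcal C}\mathbf 1_{\Delta\le\log d}\,e^{-2z^2}]\big)^2\le\mathcal F\cdot\mathbb E\big[(1+e^{\widetilde\Delta})e^{-4z^2}\big].$$
By (20) and (22), the left side is at least $cI^2$. By Lemma 10, the last expectation is at most $C_aI$. Hence $\mathcal F\ge c_aI$, which proves (21).

Take $s=\varepsilon/(2M_0)$. By (21), the $s$-conductance of the lazy chain satisfies $\mathsf C_s\ge c_a\sqrt{h/\kappa}$. Lovász and Simonovits (1993) show that a lazy reversible chain with an $M_0$-warm start satisfies
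$$\|\mu_n-\pi\|_{\rm TV}\le M_0s+M_0e^{-n\mathsf C_s^2/2}.$$
Theorem 5 follows. ∎

## Appendix C. Proof of the lower bound

We construct a function $g$ with
$$\mathbb Eg=0,\qquad|g|\le1,\qquad\|g\|_2\ge c,\qquad\mathcal E(g):=\mathbb E\big[(1\wedge e^{-\Delta})(g(y)-g(x))^2\big]\lesssim h_\star/\kappa .\tag{23}$$
This suffices. The law $\mu_0=(1+g)\pi$ is $2$-warm, and the lazy kernel $T$ is positive semidefinite. Jensen's inequality for the spectral measure of $T$ gives
$$2\|\mu_n-\pi\|_{\rm TV}\ge\mathbb E[g\,T^ng]\ge\|g\|_2^2\,(1-Ch_\star/\kappa)^n ,$$
and $h_\star/\kappa\le2d^{-1/3}$ by (3).

Milman (2009) proved that a log-concave measure with Poincaré constant $\kappa$ admits a $1$-Lipschitz function with mean absolute deviation at least $c\sqrt\kappa$. The variance of this function is at most $\kappa$. Center it, clip it at $\pm C\sqrt\kappa$, and rescale. We obtain $f_0$ with
$$|f_0|\le\tfrac12,\qquad\operatorname{Var}f_0\ge c,\qquad\ell:=\operatorname{Lip}(f_0)\lesssim\kappa^{-1/2}.$$

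If $h>d^{-4/15}$, take $g=f_0-\mathbb Ef_0$. Lemma 11 gives $\mathcal E(g)\le\mathsf a(h)\lesssim1/d\le h_\star/\kappa$.

Now let $h\le d^{-4/15}$. We first smooth $f_0$. Let $\xi$ be a standard Gaussian vector and $s>0$ a small universal constant. Define
$$f_1(u)=\mathbb E[f_0(x)\mid x+\sqrt s\,\xi=u],\qquad f(x)=\mathbb E_xf_1(x+\sqrt s\,\xi).$$
The conditional law of $x$ given $u$ has Poincaré constant at most $s$. It follows that $\nabla f_1(u)=s^{-1}\operatorname{Cov}(f_0,x\mid u)$ has norm at most $\ell$, and that $\|f-f_0\|_2\le\sqrt s\,\ell$.

Thus $\operatorname{Var}f\ge c$ and $|\nabla f|\le\ell$. Bessel's inequality gives $|\nabla^2f|\le\ell/\sqrt s$.

Let $Y_t=\mathbb E_x\nabla f(X_t)$. Itô's formula gives
$$Qf-f=\int_0^h\big(\operatorname{div}_\pi Y_t+t\,\langle H,\mathbb E_x\nabla^2f(X_t)\rangle\big)\,dt .$$
By Lemma 13, $\|Qf-f\|_2\lesssim h+h^2\sqrt d\lesssim d^{-1/30}$. Let $g$ be $\frac12(f+Qf)$ minus its mean. Then the first three properties in (23) hold.

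For the last one, put $F=f(y)-Qf(x)$, so that $2(g(y)-g(x))=F-F^*$. The Gaussian case of Lemma 12 gives $\|F\|_4\lesssim\ell\sqrt h$. By (5), the measure $(1\wedge e^{-\Delta})\,d\mathbb P$ is invariant under time reversal. Therefore
$$\mathcal E(g)\le\mathbb E[(1\wedge e^{-\Delta})F^2]\le\mathsf a(h)^{1/2}\|F\|_4^2\lesssim h\,\mathsf a(h)^{1/2}/\kappa .$$
Finally, $\sigma^2(h)\gtrsim h/h_\star$ for $h\ge h_\star$, so Lemma 11 gives $h\,\mathsf a(h)^{1/2}\lesssim h_\star$. This proves (23) and Theorem 7. ∎
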